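\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[A hyperbolic wave-transport formulation for perfect fluids]{A Hyperbolic Wave-Transport Formulation for General Perfect Fluids: Null Structures and Sharp Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
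We rewrite the Euler equations of a perfect fluid as a closed system of covariant wave equations and transport equations whose derivative-quadratic terms are null forms of the acoustical metric. Unlike the formulations of Luk--Speck, Speck, and Disconzi--Speck, the system has no div-curl part. It is equivalent to the Euler equations and reduces to symmetric hyperbolic form without loss of derivatives. It applies to Newtonian and relativistic fluids, in every dimension $n\ge2$ and on curved backgrounds.

As a consequence, the vorticity and the entropy gain one derivative along acoustically spacelike and null hypersurfaces, and they also gain one for the Einstein--Euler system. We show that the gain cannot be increased. For Newtonian flow, we prove the gain at every Sobolev level $q\ge1$ with constants that depend only on Lipschitz bounds. This yields local existence and uniqueness in three dimensions for velocity and pressure in $H^{13/6+}$ and vorticity and entropy gradient in $H^{3/2+}$. At this vorticity regularity, the previous requirement on the velocity was $H^{5/2}$.
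\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and summary of main results}

Our main result is Theorem~\ref{T:MAIN}, which strengthens the formulation of the $3D$ compressible Euler equations found by Speck \cite{S}. His system consists of covariant wave equations, transport equations, and two transport-div-curl systems, and all of its derivative-quadratic terms are null forms. Elliptic estimates for the div-curl systems make the vorticity and the entropy gradient as regular as the velocity.

We keep the null structure and the gain of a derivative, and we remove the elliptic part. The vorticity and the entropy gradient satisfy covariant wave equations of their own. These equations appear to lose a derivative, but a change of the energy current recovers it. The derivation uses only the variational structure of the equations, so one short computation covers Newtonian and relativistic fluids at once.

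\subsection{Paper outline}
The rest of this section introduces the equations and discusses earlier work. Section~\ref{S:GEO} contains the geometric background. In Section~\ref{S:RESULTS} we state the results and deduce the hyperbolicity of the new system. Section~\ref{S:REG} proves the regularity theorems. The computation behind Theorem~\ref{T:MAIN}, which is independent of the other proofs, is in Section~\ref{S:PROOF}.

\subsection{Notation}
Coordinates are $x^0=t,x^1,\dots,x^n$, with $n\ge2$. Greek indices run from $0$ to $n$, Latin indices from $1$ to $n$, and repeated indices are summed. We write $\p$ for the spacetime gradient, $\nabla$ for the spatial gradient, and $\Delta_j$ for the spatial Littlewood--Paley projections. We use standard product, commutator and paraproduct estimates, and the standard theory of symmetric hyperbolic systems, as in \cite{BCD,K}.

\subsection{Basic background on perfect fluids}
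The unknown is $\Psi=(\beta,s)$, where $\beta=\beta_\mu dx^\mu$ is the momentum one-form and $s$ is the entropy. The background (a metric or a potential, for example) is an array of functions $\gamma=\gamma(x)$. A fluid is specified by a smooth function $\cL(\beta,s,\gamma)$ on an open set $\cO$. With subscripts $s$ and $\gamma$ denoting partial derivatives, set
\[
J^\mu:=\frac{\p\cL}{\p\beta_\mu},\qquad \Theta:=\cL_s,\qquad G^{\mu\nu}:=\frac{\p J^\mu}{\p\beta_\nu}.
\]
Then $G$ is symmetric and $\p\Theta/\p\beta_\mu=J_s^\mu$. We assume throughout:
\begin{equation}\label{E:HYP}
G\text{ has signature }(-,+,\dots,+),\quad J\text{ is $G$-timelike},\quad G^{00}<0<J^0\quad\text{on }\cO.
\end{equation}
The \emph{vorticity} and the \emph{entropy gradient} are
\[
W_{\mu\nu}:=\p_\mu\beta_\nu-\p_\nu\beta_\mu,\qquad S_\mu:=\p_\mu s,
\]
and $\omega_{ij}:=W_{ij}$ is the spatial vorticity. The \emph{Euler equations} are
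\begin{equation}\label{E:EULER}
\p_\mu J^\mu=0,\qquad J^\mu S_\mu=0,\qquad J^\mu W_{\mu\nu}=\Theta S_\nu .
\end{equation}

To see the usual models, write the pressure as $p(h,s)$, where $h$ is the enthalpy. Thus $dp=\varrho\,dh-\varrho\theta\,ds$, where $\varrho>0$ is the (particle) density and $\theta$ is the temperature.

\smallskip
\noindent\emph{Newtonian fluids.} Let $m$ be a Riemannian metric and $\varphi$ a potential, and take
\[
\gamma=(m,\varphi),\qquad h=-\beta_0-\tfrac12m^{ij}\beta_i\beta_j-\varphi,\qquad \cL=-\sqrt{\det m}\;p(h,s).
\]
With $v^i=m^{ij}\beta_j$, $D_t=\p_t+v^i\p_i$ and $c^{-2}=\varrho_h/\varrho$, we find
\[
J=\sqrt{\det m}\,\varrho D_t,\qquad G=\sqrt{\det m}\,\varrho c^{-2}\big(-D_t\otimes D_t+c^2m^{-1}\big).
\]
So \eqref{E:HYP} says that $c^2>0$. Any equation of state $p(\varrho,s)$ with positive sound speed is included: define $h$ by $\p h/\p p=1/\varrho$ at fixed $s$. For Euclidean $m$ and $\varphi=0$, with $\tau:=1/\varrho$, the system \eqref{E:EULER} is
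\begin{equation}\label{E:NEWTON}
D_tp+\varrho c^2\dv v=0,\qquad D_tv+\tau\nabla p=0,\qquad D_ts=0 .
\end{equation}
For $n=3$ this is the system of \cite{S}.

\smallskip
\noindent\emph{Relativistic fluids.} Let $\gamma=g$ be a Lorentzian metric, and take
\[
h=(-g^{\mu\nu}\beta_\mu\beta_\nu)^{1/2},\qquad \cL=-\sqrt{|\det g|}\;p(h,s).
\]
With $u^\mu=g^{\mu\nu}\beta_\nu/h$ and $c^{-2}=h\varrho_h/\varrho$, we find
\[
J=\sqrt{|\det g|}\,\varrho u,\qquad G=\sqrt{|\det g|}\,\varrho h^{-1}\big(g^{-1}+(1-c^{-2})u\otimes u\big).
\]
Here \eqref{E:EULER} is the Carter--Lichnerowicz form of the relativistic Euler equations. Condition \eqref{E:HYP} holds if $0<c\le1$, $g^{00}<0$ and $u^0>0$.

\begin{definition}[\textbf{Modified fluid variables}]\label{D:MOD}
We define
\[
\cC_\lambda:=G^{\mu\nu}\p_\mu W_{\nu\lambda}-J_s^\mu\p_\mu S_\lambda,\qquad \cD:=G^{\mu\nu}\p_\mu S_\nu ,
\]
and we form the arrays $Y:=(W,S)$, $\Phi:=(\Psi,Y)$ and $K:=(\cC,\cD)$.
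\end{definition}

\subsection{A brief summary of the main results}
For every fluid satisfying \eqref{E:HYP}, the array $\Phi$ solves covariant wave equations and $K$ solves transport equations (Theorem~\ref{T:MAIN}). This system is determined and hyperbolic, has null structure, and is equivalent to \eqref{E:EULER} (Theorem~\ref{T:STRUCTURE}). It controls $Y$ at the regularity of $\Psi$, both on compact regions (Theorem~\ref{T:LOCAL}) and in Sobolev spaces, where this is optimal (Theorem~\ref{T:RANGE}). For \eqref{E:NEWTON}, a separate argument extends the gain below the classical threshold $n/2+1$ and gives rough solutions (Theorem~\ref{T:ROUGH}).

\subsection{Context for the main results}
Christodoulou \cite{Ch} used the equations $\square\beta_\lambda=0$, valid for irrotational isentropic flow, in his study of shock formation. Luk and Speck \cite{LS1} found the wave-transport-div-curl structure for barotropic flow with vorticity, and Speck \cite{S} added entropy. Disconzi and Speck \cite{DS} treated relativistic fluids on Minkowski space $\R^{1+3}$ and proved the gain of a derivative there. The idea of modified variables that solve good transport equations is theirs. Extensions to other dimensions and to curved spacetimes are anticipated, but not carried out, in \cite{S} and \cite{DS} respectively. The description of a fluid by $\beta$ goes back to Lichnerowicz \cite{Li} and Carter \cite{Ca}.

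Elliptic estimates are difficult to localize. Abbrescia and Speck \cite{AS1} overcame this for \eqref{E:NEWTON} in three dimensions by a delicate analysis of the boundary terms in div-curl identities. They obtained spacetime $L^2$ control of the first derivatives of the vorticity and the entropy gradient on compact regions, and they used it in \cite{AS2} to construct Cauchy horizons. Theorem~\ref{T:LOCAL} gives this control for all fluids. It also controls the full gradient $\p Y$ on the future boundary of the region, whether spacelike or null. We make no claim about estimates that hold up to a shock, for which see \cite{LS2,AS2}.

Rough solutions with vorticity in three dimensions were constructed by Disconzi, Luo, Mazzone and Speck \cite{DLMS} and by Wang \cite{W}. Wang treated barotropic flow with $(v,\omega)\in H^{2+}\times H^{2+}$ and conjectured that $H^{2+}\times H^{3/2+}$ suffices. Andersson and Zhang \cite{AZ} reached $H^{2+}\times H^2$ for barotropic flow, and $H^{5/2}\times H^{3/2+}$ with entropy. Theorem~\ref{T:ROUGH} lowers $5/2$ to any exponent above $13/6$, for existence and uniqueness. The conjecture remains open for velocity exponents in $(2,13/6]$.

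The proof of Theorem~\ref{T:ROUGH} uses Tataru's Strichartz estimates \cite{T} and the Cauchy invariants. That the latter improve the regularity of the flow map is known; see \cite{CLS}, and see \cite{AK} for a low regularity use in elasticity. Integration by parts along the flow was used to cancel top-order terms in \cite{W}. The new point is an estimate whose constant involves no derivative of the vorticity.

\section{Geometric background and null forms}\label{S:GEO}

\begin{definition}[\textbf{Operators and standard null forms}]
For scalar functions $\phi,\psi$ we set
\begin{align*}
\B\phi&:=J^\mu\p_\mu\phi, &\square\phi&:=\p_\mu(G^{\mu\nu}\p_\nu\phi),\\
Q(\phi,\psi)&:=G^{\mu\nu}\p_\mu\phi\,\p_\nu\psi, &Q_{\mu\nu}(\phi,\psi)&:=\p_\mu\phi\,\p_\nu\psi-\p_\nu\phi\,\p_\mu\psi .
\end{align*}
Tensor components are treated as scalars. Indices on $W$ and $S$ are raised with $G$.
\end{definition}

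Since $n\ge2$, there is a Lorentzian metric $\tilde g$ with $\sqrt{|\det\tilde g|}\,\tilde g^{-1}=G$. It is conformal to the usual acoustical metric, and $\square=\sqrt{|\det\tilde g|}\,\square_{\tilde g}$. A conformal change of $\tilde g$ alters $\square$ only by a factor and a null form $Q$.

Our energy currents are built from the matrices
\[
A^{\mu\kappa\nu}:=J^\mu G^{\kappa\nu}-J^\nu G^{\kappa\mu}-J^\kappa G^{\mu\nu},
\]
which are symmetric in $\kappa,\nu$. We write $A^\mu(X,X)=A^{\mu\kappa\nu}X_\kappa X_\nu$. Up to a factor, this is the energy-momentum tensor of the wave equation contracted with $J$. For every one-form $X$,
\begin{equation}\label{E:A}
A^{\mu\kappa\nu}\p_\mu X_\nu=G^{\kappa\nu}J^\mu(\p_\mu X_\nu-\p_\nu X_\mu)-J^\kappa G^{\mu\nu}\p_\mu X_\nu .
\end{equation}

\begin{lemma}[\textbf{Positivity}]\label{L:POS}
The matrix $A^0$ is positive definite, and $\xi_\mu A^\mu$ is singular exactly when $J\cdot\xi=0$ or $G(\xi,\xi)=0$. If $|\xi|=1$, $G(\xi,\xi)\le0$ and $J\cdot\xi>0$, then, uniformly on compact subsets of $\cO$,
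\[
J\cdot\xi\gtrsim1,\qquad \xi_\mu A^\mu(X,X)\ge0,\qquad |X|^2\lesssim\xi_\mu A^\mu(X,X)+(J\cdot X)^2 .
\]
\end{lemma}

\begin{proof}
In a $G$-orthonormal frame whose time axis is $J$, the form $\xi_\mu A^\mu(X,X)$ is a positive multiple of $\xi_0(X_0^2+|X'|^2)-2X_0\,\xi'\cdot X'$. Its determinant is $\xi_0^{n-1}(\xi_0^2-|\xi'|^2)$. It is positive definite if $\xi_0>|\xi'|$, which holds for $\xi=dt$. It is at least $\xi_0(|X'|-|X_0|)^2$ if $\xi_0\ge|\xi'|$.
\end{proof}

\begin{lemma}[\textbf{Symmetric form of the Euler equations}]\label{L:SYM}
The system \eqref{E:EULER} is equivalent to a symmetric hyperbolic system for $\Psi$.
\end{lemma}

\begin{proof}
Since $J$ is not null, there is a unique covector $z=z(\Psi,\gamma)$ such that $G^{\mu\nu}z_\nu-J_s^\mu$ is parallel to $J^\mu$ and $J\cdot z=\Theta$. If $\B s=0$, then \eqref{E:A} gives
\[
A^{\mu\kappa\nu}(\p_\mu\beta_\nu+z_\nu\p_\mu s)-J^\kappa J_\gamma^\mu\p_\mu\gamma
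=G^{\kappa\nu}(J^\mu W_{\mu\nu}-\Theta S_\nu)-J^\kappa\p_\mu J^\mu .
\]
The two terms on the right are $G$-orthogonal. So \eqref{E:EULER} holds if and only if $\B s=0$ and the left side vanishes. Adding $z_\kappa$ times the latter equation to $\B s=0$ gives a symmetric system with quadratic forms $A^\mu(\dot\beta+z\dot s,\dot\beta+z\dot s)+J^\mu\dot s^2$.
\end{proof}

\section{Precise statement of the main results}\label{S:RESULTS}

\subsection{The new formulation}
We use the abbreviations
\begin{align*}
a^\sigma_\lambda&:=J_s^\sigma S_\lambda+J_\gamma^\sigma\p_\lambda\gamma, & b_\lambda&:=\Theta_sS_\lambda+\Theta_\gamma\p_\lambda\gamma,\\
Z^\mu_\sigma&:=G^{\mu\nu}W_{\nu\sigma}-J_s^\mu S_\sigma, & N^{\mu\kappa}&:=W^{\mu\kappa}+S^\mu J_s^\kappa-J_s^\mu S^\kappa .
\end{align*}
They are smooth functions of $(\Phi,\gamma,\p\gamma)$, and $N$ is antisymmetric.

\begin{theorem}[\textbf{The wave-transport formulation}]\label{T:MAIN}
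Assume \eqref{E:HYP}, and let $\Psi$ solve \eqref{E:EULER} with $\Psi,\gamma\in C^1\cap H^2_{loc}$. Then the following equations hold in the sense of distributions.

\smallskip
\noindent\underline{\upshape\textbf{Covariant wave equations}}
\begin{align}
\square\beta_\lambda&=\cC_\lambda+W_{\nu\lambda}\p_\mu G^{\mu\nu}-S_\lambda\p_\mu J_s^\mu-\p_\mu(J_\gamma^\mu\p_\lambda\gamma),\label{E:WBETA}\\
\square s&=\cD+S_\nu\p_\mu G^{\mu\nu},\label{E:WENT}\\
\square W_{\alpha\lambda}&=\p_\alpha\cC_\lambda-\p_\lambda\cC_\alpha+Q_{\mu\alpha}(G^{\mu\nu},W_{\nu\lambda})-Q_{\mu\lambda}(G^{\mu\nu},W_{\nu\alpha})+Q_{\alpha\lambda}(J_s^\mu,S_\mu),\label{E:WW}\\
\square S_\lambda&=\p_\lambda\cD+Q_{\mu\lambda}(G^{\mu\nu},S_\nu).\label{E:WS}
\end{align}
\noindent\underline{\upshape\textbf{Transport equations}}
\begin{align}
\B\cC_\lambda&=S_\lambda\square\Theta-W_{\sigma\lambda}\square J^\sigma+\mathfrak Q_\lambda+\mathfrak L_\lambda,\label{E:TC}\\
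\B\cD&=-S_\sigma\square J^\sigma-2Q(J^\sigma,S_\sigma)+J^\sigma Q_{\sigma\mu}(G^{\mu\nu},S_\nu).\label{E:TD}
\end{align}
Here
\begin{align*}
\mathfrak Q_\lambda:={}&J^\sigma Q_{\sigma\mu}(G^{\mu\nu},W_{\nu\lambda})-J^\sigma Q_{\sigma\mu}(J_s^\mu,S_\lambda)-2Q(J^\sigma,W_{\sigma\lambda})\\
&+Q(\Theta,S_\lambda)+J_s^\mu Q(\beta_\mu,S_\lambda)-Q_{\mu\lambda}(N^{\mu\kappa},\beta_\kappa),\\
\mathfrak L_\lambda:={}&-\tfrac12\p_\lambda(N^{\mu\kappa}W_{\mu\kappa})-\p_\mu(Z^\mu_\sigma a^\sigma_\lambda+S^\mu b_\lambda)\\
&-(\tfrac12W^{\nu\sigma}+G^{\mu\nu}a^\sigma_\mu)\p_\lambda W_{\nu\sigma}+J_s^\mu(G^{\sigma\kappa}W_{\mu\kappa}+a^\sigma_\mu)\p_\sigma S_\lambda .
\end{align*}
In addition,
\begin{equation}\label{E:TY}
\B S_\lambda=-S_\sigma\p_\lambda J^\sigma,\qquad
\B W_{\nu\lambda}=-W_{\sigma\lambda}\p_\nu J^\sigma-W_{\nu\sigma}\p_\lambda J^\sigma+S_\lambda\p_\nu\Theta-S_\nu\p_\lambda\Theta .
\end{equation}
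\end{theorem}

The terms $\square J^\sigma$ and $\square\Theta$ are abbreviations. With $w=(\Psi,\gamma)$, we expand them by
\begin{equation}\label{E:CHAIN}
\square f(w)=\frac{\p f}{\p w^I}\,\square w^I+\frac{\p^2f}{\p w^I\p w^{I'}}\,Q(w^I,w^{I'})
\end{equation}
and substitute \eqref{E:WBETA}--\eqref{E:WENT} for $\square\Psi$. With this convention, and with $\Psi,Y,K$ regarded as independent unknowns, we call \eqref{E:WBETA}--\eqref{E:TD} the \emph{wave-transport system}. It has one equation for each unknown.

\begin{remark}[\textbf{Comparison with} \cite{S}]
For \eqref{E:NEWTON} we have $\beta_i=v^i$, and $\ln\varrho$ is a function of $\Psi$. So \eqref{E:WBETA}, \eqref{E:WENT} and \eqref{E:CHAIN} give wave equations with null forms for the variables of \cite{S}. Our $\cC$ and $\cD$ play the role of the modified variables there. Equations \eqref{E:WW}--\eqref{E:WS} replace the div-curl systems.
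\end{remark}

\subsection{The structure of the system}

\begin{theorem}[\textbf{Null structure, hyperbolicity, and equivalence}]\label{T:STRUCTURE}
\leavevmode
\begin{enumerate}
\item[(a)] The wave-transport system has the form
\[
\square\Phi=\p_\mu F^\mu+\cN_\Phi,\qquad \B K=\cN_K,
\]
where $F^\mu$ is linear in $K$ with constant coefficients. With $f=f(\Phi,\gamma,\p\gamma)$ smooth, every term of $\cN_\Phi$ and $\cN_K$ is of one of three types:
\begin{enumerate}
\item[\textbf{i)}] $f$ or $f\,\p^2\gamma$;
\item[\textbf{ii)}] $f\,\p\Phi$ or $fK$;
\item[\textbf{iii)}] $f$ times a standard null form in an entry of $\Psi$ and an entry of $\Phi$.
\end{enumerate}
In the equations for $Y$ and $K$, every term has a factor $Y$, $\p Y$ or $K$.
\item[(b)] There is an array $H$, linear in $K$ with coefficients smooth in $(\Psi,\gamma)$, with the following property. For every solution, $(\Phi,X,K)$ with $X:=\p\Phi-H$ solves a first-order symmetric hyperbolic system with principal part $\operatorname{diag}(\B,A^\mu\p_\mu,\B)$. Its right side is a smooth function of $(\Phi,X,K,\gamma,\p\gamma,\p^2\gamma)$.
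\item[(c)] Let $\gamma$ be smooth, and let $(\Phi,K)$ be a smooth solution of the wave-transport system on $[0,T]\times\T^n$. Suppose that $(\Phi,\p_t\Phi,K)|_{t=0}$ are the values computed from $\Psi|_{t=0}$ by \eqref{E:EULER} and the definitions of $Y$ and $K$. Then $\Psi$ solves \eqref{E:EULER}, and $Y$ and $K$ are given by their definitions.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Apply the chain rule to $G,J,J_s,\Theta,N$ in Theorem~\ref{T:MAIN}, and use \eqref{E:CHAIN}. In each null form, at least one argument is a function of $(\Psi,\gamma)$ alone. A null form in which one argument is an entry of $\gamma$ is of type i) or ii).

(b) For each entry of $\Phi$, decompose
\[
F^\mu=eJ^\mu+G^{\mu\nu}H_\nu,\qquad J^\nu H_\nu=0 .
\]
This is possible because $J$ is not null, and $e$ and $H$ are linear in $K$. Then $X_\nu=\p_\nu\Phi-H_\nu$ satisfies
\begin{align}
\B\Phi&=J^\nu X_\nu,\label{E:X0}\\
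G^{\mu\nu}\p_\mu X_\nu&=\B e+e\,\p_\mu J^\mu-X_\nu\p_\mu G^{\mu\nu}+\cN_\Phi,\label{E:X1}\\
J^\mu(\p_\mu X_\nu-\p_\nu X_\mu)&=-\B H_\nu-H_\mu\p_\nu J^\mu .\label{E:X2}
\end{align}
Equation \eqref{E:X1} is the wave equation, and \eqref{E:X2} follows by differentiating $J^\mu H_\mu=0$. The key point is that $K$ is differentiated only in the direction $\B$. We may therefore substitute $\B K=\cN_K$ and $\p\Phi=X+H$, after which no derivative of an unknown remains on the right. By \eqref{E:A}, equations \eqref{E:X1}--\eqref{E:X2} give $A^\mu\p_\mu X$. Lemma~\ref{L:POS} completes the proof.

(c) By Lemma~\ref{L:SYM}, there is a local smooth solution of \eqref{E:EULER} with data $\Psi|_{t=0}$. By Theorem~\ref{T:MAIN} it solves the wave-transport system, with the same Cauchy data. By (b) and uniqueness for symmetric hyperbolic systems, the two solutions agree while both exist. The Euler solution therefore stays bounded in $C^1$ and in a compact subset of $\cO$, so it extends to $[0,T]$.
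\end{proof}

\subsection{The regularity properties}
In the next theorem, $Y$ is estimated at the level of $k+1$ derivatives of $\Psi$, while the constant involves only $k$ of them.

\begin{theorem}[\textbf{Localized gain of one derivative}]\label{T:LOCAL}
Let $\Psi$ be a smooth solution of \eqref{E:EULER} on a compact spacetime region $\cM$ with Lipschitz boundary. Suppose that the outward Euclidean unit conormal $\xi$ satisfies $G(\xi,\xi)\le0$ almost everywhere, and let $\p_\pm\cM$ be the part of the boundary where $\pm J\cdot\xi>0$. Then for every integer $k\ge1$,
\[
\int_{\p_+\cM}|\p^{\le k}Y|^2+\int_{\cM}|\p^{\le k}Y|^2\le C\int_{\p_-\cM}|\p^{\le k}Y|^2 .
\]
The measures are Euclidean. The constant depends only on $k$, the extent of $\cM$ in time, a compact subset of $\cO$ containing the range, $\|\Psi\|_{C^k(\cM)}$ and $\|\gamma\|_{C^{k+1}(\cM)}$.
\end{theorem}

\begin{theorem}[\textbf{The exact range of the gain}]\label{T:RANGE}
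Let $r>n/2+1$, and let space be $\T^n$ or $\R^n$. Let $\Psi$ solve \eqref{E:EULER} with range in a compact subset of $\cO$. Assume that, up to additive constants in $\Psi$ and $\gamma$,
\[
\Psi\in C([0,T];H^r),\qquad \p^j\gamma\in C([0,T];H^{r+1-j})\quad(j=0,1,2).
\]
\begin{enumerate}
\item[(a)] If $1\le q\le r$ and $(\omega,\nabla s)|_{t=0}\in H^q$, then $(\omega,\nabla s)\in C([0,T];H^q)$. This applies in particular to solutions of the Einstein--Euler equations in wave coordinates on $[0,T]\times\T^n$ with the standard regularity $(g,\p_tg,\Psi)\in C([0,T];H^{r+1}\times H^r\times H^r)$.
\item[(b)] The bound $q\le r$ is optimal. For every equation of state there is such a solution of \eqref{E:NEWTON} on $\T^n$ with $(\omega,\nabla s)|_{t=0}\in C^\infty$, for which neither $\omega$ nor $\nabla s$ lies in $L^\infty([0,T'];H^q)$ for any $q>r$ and $T'>0$.
\end{enumerate}
\end{theorem}

For \eqref{E:NEWTON} on $\R^n$, fix a constant state $(\bar p,0,\bar s)$ and write $U=(p-\bar p,v,s-\bar s)$. A state is \emph{admissible} if $\varrho>0$ and $c>0$.

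\begin{theorem}[\textbf{The gain below the classical threshold}]\label{T:ROUGH}
\leavevmode
\begin{enumerate}
\item[(a)] Let $q\ge1$ and $0<\delta<1$. Let $U\in C^\infty([0,T];H^\infty(\R^n))$ solve \eqref{E:NEWTON} with range in a compact set $\mathcal K$ of admissible states, and suppose that
\[
T+\int_0^T\|\p U\|_{L^\infty}dt+\sup_t\|U\|_{C^\delta}+\|(\omega,\nabla s)(0)\|_{L^\infty}\le M .
\]
Then, with $C=C(q,\delta,\mathcal K,M)$,
\[
\sup_t\|(U,\omega,\nabla s)(t)\|_{H^q}\le C\|(U,\omega,\nabla s)(0)\|_{H^q}.
\]
\item[(b)] Let $n=3$, $r>13/6$ and $3/2<q\le r$. Let $U_0\in H^r$ have range in a compact set of admissible states, and let $(\omega_0,\nabla s_0)\in H^q$. Then there is a $T>0$, depending only on $r$, $q$, that set and these norms, such that \eqref{E:NEWTON} has a unique solution with data $U_0$ and
\[
U\in L^\infty_TH^r\cap C_TL^2,\qquad(\omega,\nabla s)\in L^\infty_TH^q,\qquad \p U\in L^2_TL^\infty .
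\]
\end{enumerate}
\end{theorem}

\section{Proofs of the regularity theorems}\label{S:REG}

\subsection{The linear system for the vorticity and the entropy gradient}
Fix a solution of \eqref{E:EULER}. Let $V=(Y,X,K)$, where $X$ now denotes only the components $\p Y-H$. By Theorem~\ref{T:STRUCTURE}(a), each term in the equations for $V$ has a factor $Y$, $\p Y=X+H$ or $K$, and at most one factor among $\p Y$ and $K$. We regard the remaining factors as coefficients, recalling that $Y$ is itself a function of $\p\Psi$. Thus
\begin{equation}\label{E:LIN}
\mathbb A^\mu\p_\mu V=\mathbb M\,V,\qquad \mathbb A^\mu:=\operatorname{diag}(J^\mu,A^\mu,J^\mu),
\end{equation}
where $\mathbb M$ is a smooth function of $(\Psi,\p\Psi,\gamma,\p\gamma,\p^2\gamma)$. By Definition~\ref{D:MOD}, $V$ and $(Y,\p Y)$ are linear functions of each other, with coefficients smooth in $(\Psi,\gamma)$.

\subsection{Proof of Theorem~\ref{T:LOCAL}}
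Let $\mathcal J^\mu:=\sum_{|\alpha|\le k-1}\mathbb A^\mu(\p^\alpha V,\p^\alpha V)$. Differentiating \eqref{E:LIN} and using the symmetry of $\mathbb A^\mu$, we get $|\p_\mu\mathcal J^\mu|\lesssim|\p^{\le k-1}V|^2$. Moreover
\[
\mathcal J^0\approx|\p^{\le k-1}V|^2\approx|\p^{\le k}Y|^2 .
\]
Hence $\p_\mu(e^{-\Lambda t}\mathcal J^\mu)\le-e^{-\Lambda t}|\p^{\le k}Y|^2$ for a large constant $\Lambda$. We integrate this over $\cM$. The boundary is $\p_+\cM\cup\p_-\cM$ up to a null set, and $|\xi_\mu\mathcal J^\mu|\lesssim|\p^{\le k}Y|^2$ on $\p_-\cM$. It remains to show that $\xi_\mu\mathcal J^\mu\gtrsim|\p^{\le k}Y|^2$ on $\p_+\cM$.

By Lemma~\ref{L:POS}, $\xi_\mu\mathcal J^\mu$ controls $|\p^{\le k-1}Y|^2+|\p^{\le k-1}K|^2$. It also controls $|\p^\alpha X|^2$ for $|\alpha|\le k-1$, up to the term $|J\cdot\p^\alpha X|^2$. By \eqref{E:X0} and \eqref{E:TY}, $J\cdot X=\B Y$ is linear in $Y$, with coefficients smooth in $(\Psi,\p\Psi,\gamma,\p\gamma)$. The Leibniz rule then gives $|J\cdot\p^\alpha X|\lesssim|\p^{\le k-1}Y|$, which is already controlled. \qed

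\subsection{Proof of Theorem~\ref{T:RANGE}}
(a) By Lemma~\ref{L:SYM}, $\p^j\Psi\in C_TH^{r-j}$ for $j=1,2$. Since $r>2$, Theorem~\ref{T:MAIN} applies and $V\in C_TL^2$ solves \eqref{E:LIN}. Up to constants, $\mathbb A^\mu\in C_TH^r\cap C^1_TH^{r-1}$ and $\mathbb M\in C_TH^{r-1}$. A linear symmetric hyperbolic system with such coefficients is well-posed in $H^\rho$ for $0\le\rho\le r-1$, with uniqueness in $C_TL^2$.

By \eqref{E:EULER}, the time components of $Y$ are linear in $(\omega,\nabla s)$ with $H^r$ coefficients. So $Y(0)\in H^q$, and \eqref{E:TY} gives $\p_tY(0)\in H^{q-1}$. Hence $V(0)\in H^{q-1}$. It follows that $V\in C_TH^{q-1}$, and so $Y\in C_TH^q$.

In wave coordinates, the Einstein equations express $g^{\alpha\beta}\p_\alpha\p_\beta g$ as a smooth function of $(g,\p g,\Psi)$. Therefore $\p_t^2g\in C_TH^{r-1}$, and $\gamma=g$ satisfies the hypothesis.

(b) Take data depending only on $x^1$, with constant density $\bar\varrho$, entropy $s_0$, and velocity $(u_0,w_0,0,\dots,0)$. Let $s_0$ and $w_0$ be smooth, with $s_0'w_0'\ne0$ on an open interval $I$. Let $u_0\in H^r(\T)$ be compactly supported in $I$ and belong to no $H^q$ with $q>r$. By uniqueness, the solution keeps this symmetry.

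Let $y\mapsto\chi(t,y)$ be the flow of $v^1$, let a hat denote composition with $\chi$, and put $\zeta=\p_y\chi=\bar\varrho/\hat\varrho$. Iterating this identity shows that $\chi-\mathrm{id}$ is bounded in $H^{r+1}$. So composition with $\chi$ is bounded on $H^q$ for $0\le q\le r+1$. Since $s$ and $v^2$ are transported,
\[
\widehat{\p_1s}=\frac{s_0'}{\zeta},\qquad \hat\omega_{12}=\frac{w_0'}{\zeta},\qquad
\p_t\zeta=\p_y\hat v^1,\qquad \bar\varrho\,\p_t^2\zeta=-\p_y^2\big[p(\bar\varrho/\zeta,s_0)\big].
\]

Suppose that $\omega$ or $\nabla s$ lies in $L^\infty_{T'}H^q$, where we may assume $r<q\le r+1$. Then $\zeta\in L^\infty_{T'}H^q_{loc}(I)$, and hence $\p_t^2\zeta\in L^\infty_{T'}H^{q-2}_{loc}(I)$. Let $f$ be the product of $\zeta$ with a cutoff in $I$ that equals $1$ on the support of $u_0$. Then $\p_tf(0)=u_0'$. Taylor's formula on $[0,2^{-j}]$ gives, for large $j$,
\[
\|\Delta_ju_0'\|_{L^2}\lesssim2^j\sup_t\|\Delta_jf\|_{L^2}+2^{-j}\sup_t\|\Delta_j\p_t^2f\|_{L^2}\lesssim2^{j(1-q)} .
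\]
So $u_0\in H^{q'}$ for every $q'<q$, a contradiction. \qed

\subsection{Proof of Theorem~\ref{T:ROUGH}(a)}
The first lemma integrates a product in time without losing a derivative.

\begin{lemma}\label{L:BIL}
For $q>0$ and $f,g\in C^\infty([t_0,t_1];H^\infty(\R^n))$,
\[
\Big\|\int_{t_0}^{t_1}f\,\p_tg\,dt\Big\|_{H^q}\lesssim\sup_t\|f\|_{L^\infty}\sup_t\|g\|_{H^q}
+\int_{t_0}^{t_1}\big(\|\p_tf\|_{L^\infty}\|g\|_{H^q}+\|\p_tg\|_{L^\infty}\|f\|_{H^q}\big)dt .
\]
\end{lemma}

\begin{proof}
Bony's decomposition gives $f\p_tg=\p_t(T_fg)-T_{\p_tf}\,g+T_{\p_tg}f+R(\p_tg,f)$. For $q>0$, the paraproduct $T$ and the remainder $R$ map $L^\infty\times H^q$ to $H^q$.
\end{proof}

\begin{lemma}\label{L:COMP}
Let $q\ge1$, $0\le\delta<1$, and $\chi=\mathrm{id}+\zeta$, with $\zeta\in H^\infty(\R^n)$ and $\|\nabla\zeta\|_{L^\infty}$ sufficiently small. Then, with $C^0:=L^\infty$,
\[
\|f\circ\chi\|_{H^q}\lesssim\|f\|_{H^q}+\|f\|_{C^\delta}\|\nabla\zeta\|_{H^{q-\delta}} .
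\]
\end{lemma}

\begin{proof}
For $j\ge0$, let $f_j$ and $\zeta_j$ be the truncations to frequencies $\lesssim2^j$. The maps $\chi$ and $\chi_j=\mathrm{id}+\zeta_j$ are uniformly bi-Lipschitz, and $\|\nabla f_j\|_{L^\infty}\lesssim2^{j(1-\delta)}\|f\|_{C^\delta}$. Fix an integer $k>q+1$. The mean value theorem, and the chain rule with the Gagliardo--Nirenberg inequalities, give
\begin{align*}
\|f\circ\chi-f_j\circ\chi_j\|_{L^2}&\lesssim\|f-f_j\|_{L^2}+\|\nabla f_j\|_{L^\infty}\|\zeta-\zeta_j\|_{L^2},\\
\|\nabla^k(f_j\circ\chi_j)\|_{L^2}&\lesssim\|\nabla^kf_j\|_{L^2}+\|\nabla f_j\|_{L^\infty}\|\nabla^k\zeta_j\|_{L^2}.
\end{align*}
Now $\|\Delta_j(f\circ\chi)\|_{L^2}$ is bounded by the first line plus $2^{-jk}$ times the second. Multiply by $2^{jq}$ and sum in $\ell^2$. The low frequencies are bounded by $\|f\|_{L^2}$.
\end{proof}

We turn to the theorem. Implicit constants depend on $q,\delta,\mathcal K,M$. The standard energy estimate gives $\sup_t\|U\|_{H^q}\lesssim\|U(0)\|_{H^q}$. The transport equations for $\omega$ and $\nabla s$ give $\sup_t\|(\omega,\nabla s)\|_{L^\infty}\lesssim1$. We split $[0,T]$ into at most $1+M/\eta$ intervals on which $\int\|\p U\|_{L^\infty}dt\le\eta$, with $\eta$ small. It suffices to treat one such interval $[t_0,t_1]$.

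Let $\chi(t,y)$ be the flow of $v$ with $\chi(t_0,\cdot)=\mathrm{id}$. Let a hat denote composition with $\chi$, and let a subscript $0$ denote values at $t_0$. Put $E^j_a=\p_a\chi^j-\delta^j_a$, and
\[
\mathcal A:=\|(U,\omega,\nabla s)(t_0)\|_{H^q},\qquad \mathcal U:=\sup_t\|\hat U\|_{H^q},\qquad \mathcal E:=\sup_t\|E\|_{H^q}.
\]
Then $\|\p_tE\|_{L^\infty}+\|\p_t\hat U\|_{L^\infty}\lesssim\|\p U\|_{L^\infty}$, $\|E\|_{L^\infty}\lesssim\eta$ and $\|E\|_{L^2}\lesssim\mathcal A$.

\emph{Step 1: the Cauchy invariants.} Let
\[
\varpi_{ab}:=\hat\omega_{ij}\p_a\chi^i\p_b\chi^j=\p_a\hat v^j\p_b\chi^j-\p_b\hat v^j\p_a\chi^j .
\]
The momentum equation reads $\p_b\chi^j\p_t\hat v^j=-\hat\tau\p_b\hat p$. Take its curl, use $\tau=\tau(p,s)$ and $\hat s=s_0$, and then use the same equation to eliminate $\nabla\hat p$. This gives
\[
\p_t\varpi_{ab}=f^j_{ab}\,\p_t\hat v^j,\qquad f^j_{ab}:=\frac{\tau_s}{\tau}(\hat U)\,\big(\p_as_0\,\p_b\chi^j-\p_bs_0\,\p_a\chi^j\big).
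\]
Here $\|f\|_{L^\infty}\lesssim1$, $\|\p_tf\|_{L^\infty}\lesssim\|\p U\|_{L^\infty}$ and $\|f\|_{H^q}\lesssim\mathcal A+\mathcal U+\mathcal E$. Lemma~\ref{L:BIL} yields
\begin{equation}\label{E:VARPI}
\sup_t\|\varpi\|_{H^q}\lesssim\mathcal A+\mathcal U+\eta\mathcal E .
\end{equation}

\emph{Step 2: the flow map.} Since $\p_a\hat v^j=\p_tE^j_a$,
\[
\p_t(E^b_a-E^a_b)=\varpi_{ab}-E^j_b\p_tE^j_a+E^j_a\p_tE^j_b .
\]
By Lemma~\ref{L:BIL} and \eqref{E:VARPI}, $\|E-E^T\|_{H^q}\lesssim\mathcal A+\mathcal U+\eta\mathcal E$. Conservation of mass gives $\det(I+E)=\hat\tau/\tau_0$. As $\det(I+E)-1-\operatorname{tr}E$ vanishes to second order in $E$, the same bound holds for $\|\operatorname{tr}E\|_{H^q}$. Because $E$ is a gradient, $\|E\|_{H^q}^2=\|\operatorname{tr}E\|_{H^q}^2+\frac12\|E-E^T\|_{H^q}^2$. Hence
\[
\mathcal E\lesssim\mathcal A+\mathcal U+\eta\mathcal E .
\]
On the other hand, Lemma~\ref{L:COMP} and interpolation give, for every $\epsilon>0$,
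\[
\mathcal U\lesssim\mathcal A+\sup_t\|E\|_{H^{q-\delta}}\lesssim C_\epsilon\mathcal A+\epsilon\mathcal E .
\]
The implicit constants do not depend on $\eta$ or $\epsilon$. Taking both small, we obtain $\mathcal E+\mathcal U\lesssim\mathcal A$.

\emph{Step 3: return to Eulerian coordinates.} The functions $\hat\omega$ and $\widehat{\nabla s}$ are obtained from $\varpi$ and $\nabla s_0$ by multiplying by $(I+E)^{-1}$ in each index. So they are $O(1)$ in $L^\infty$ and $O(\mathcal A)$ in $H^q$. The matrix $\tilde E:=\nabla\chi^{-1}-I$ equals $\big((I+E)^{-1}-I\big)\circ\chi^{-1}$. Lemma~\ref{L:COMP} with $\delta=0$ gives $\|\tilde E\|_{H^q}\lesssim\mathcal E+\eta\|\tilde E\|_{H^q}$, so $\|\tilde E\|_{H^q}\lesssim\mathcal A$. The same lemma now gives $\|(\omega,\nabla s)\|_{H^q}\lesssim\mathcal A$. \qed

\subsection{Proof of Theorem~\ref{T:ROUGH}(b)}
We use Tataru's Strichartz estimate with loss \cite[Section~1]{T} in the following dyadic form. It follows from the published one by taking exponents close to $(2,\infty)$ and applying the Bernstein and H\"older inequalities.

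\begin{quote}
Let $P=\mathfrak g^{\mu\nu}\p_\mu\p_\nu$ be uniformly hyperbolic on $[0,T]\times\R^3$, with $T\le1$, bounded coefficients, $\mathfrak g^{00}=-1$ and $\|\p\mathfrak g\|_{L^1_TL^\infty}\lesssim1$. If $\epsilon>0$ and $\phi$ has spatial frequency $\approx2^j\ge1$, then
\begin{equation}\label{E:STR}
\|\p\phi\|_{L^2_TL^\infty}\lesssim2^{j(7/6+\epsilon)}\big(\|\p\phi\|_{L^\infty_TL^2}+\|P\phi\|_{L^1_TL^2}\big).
\end{equation}
\end{quote}

We first prove an a priori bound for $H^\infty$ solutions. Assume that $T\le1$ and $\int_0^T\|\p U\|_{L^\infty}dt\le\eta$. We choose $\eta$ so small that, by integration along the flow, $U$ stays in a fixed compact set of admissible states. The energy estimate gives $\|U\|_{H^r}+\|\p U\|_{H^{r-1}}\lesssim1$, and hence $\|U\|_{C^{1/2}}\lesssim1$. Since $H^q\subset L^\infty$, part (a) gives $\|(\omega,\nabla s)\|_{H^q}\lesssim1$.

Let $\mathfrak g=-D_t\otimes D_t+c^2\sum_i\p_i\otimes\p_i$. Applying $D_t$ to the first equation in \eqref{E:NEWTON} and using the second, we see that $Pp$ is a quadratic form in $\p U$ with coefficients smooth in $U$. In particular it contains no derivative of $\omega$ or $\nabla s$, and $\|Pp\|_{H^{r-1}}\lesssim\|\p U\|_{L^\infty}$. Since $\mathfrak g^{00}$ is constant, each term in the commutator of $P$ with $\Delta_j$ contains a spatial derivative of $\p p$. The standard commutator estimate gives
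\[
\|[P,\Delta_j]p\|_{L^2}\lesssim2^{-j(r-1)}\big(\|\nabla\mathfrak g\|_{L^\infty}\|\p p\|_{H^{r-1}}+\|\p p\|_{L^\infty}\|\nabla\mathfrak g\|_{H^{r-1}}\big).
\]
Therefore \eqref{E:STR} yields $\|\p\Delta_jp\|_{L^2_TL^\infty}\lesssim2^{j(13/6+\epsilon-r)}$. The low frequencies are bounded by the energy.

It follows that, for some small $\delta>0$, $\p p$ is bounded in $L^2_TC^\delta$. So is $\dv v=-\tau c^{-2}D_tp$. Since $q>3/2$, we may also assume that $(\omega,\nabla s)$ is bounded in $L^\infty_TC^\delta$. The inequality
\[
\|\nabla v\|_{L^\infty}\lesssim\|\nabla v\|_{L^2}+\|\dv v\|_{C^\delta}+\|\omega\|_{C^\delta}
\]
and the equations \eqref{E:NEWTON} now give $\|\p U\|_{L^2_TL^\infty}\le C$, with $C$ independent of $T$. If $CT^{1/2}\le\eta/2$, this improves our assumption. By continuity and the continuation criterion, the solution exists up to such a time $T$ and obeys these bounds.

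Now mollify $U_0$. The mollified data satisfy the hypotheses uniformly, so their solutions exist on a common interval with uniform bounds. Two solutions with $\p U\in L^1_TL^\infty$ obey the usual $L^2$ difference estimate for symmetric hyperbolic systems. So the approximate solutions converge in $C_TL^2$. The limit solves \eqref{E:NEWTON} and inherits the bounds. The same difference estimate gives uniqueness. \qed

\section{Proof of Theorem~\ref{T:MAIN}}\label{S:PROOF}

We use the identities $dS=0$ and $dW=0$ in the forms
\begin{equation}\label{E:CLOSED}
\p_\mu S_\lambda=\p_\lambda S_\mu,\qquad \p_\sigma W_{\nu\lambda}=\p_\nu W_{\sigma\lambda}+\p_\lambda W_{\nu\sigma},
\end{equation}
and the chain rule in the forms
\begin{equation}\label{E:DJ}
\p_\lambda J^\sigma=G^{\sigma\kappa}\p_\lambda\beta_\kappa+a^\sigma_\lambda,\qquad \p_\lambda\Theta=J_s^\kappa\p_\lambda\beta_\kappa+b_\lambda .
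\end{equation}
For functions $R^\mu$ and $f$, expanding both sides verifies that
\begin{align}
\p_\mu(R^\mu\p_\lambda f)&=\p_\lambda(R^\mu\p_\mu f)+Q_{\mu\lambda}(R^\mu,f),\label{E:I1}\\
\B(R^\mu\p_\mu f)&=\p_\mu(R^\mu\B f)+J^\sigma Q_{\sigma\mu}(R^\mu,f)-R^\mu\p_\mu J^\sigma\p_\sigma f .\label{E:I2}
\end{align}
By approximation, \eqref{E:I1} holds for $R,f\in H^1_{loc}$, and \eqref{E:I2} holds for $R,J\in C^1$ and $f\in H^1_{loc}$. All other uses of the product rule below involve only factors in $H^1_{loc}\cap L^\infty_{loc}$. So the stated regularity suffices.

\subsection{Deriving the transport equations}
Take the exterior derivatives of $J^\sigma S_\sigma=0$ and $J^\sigma W_{\sigma\lambda}=\Theta S_\lambda$, and use \eqref{E:CLOSED}. This gives \eqref{E:TY}.

Next apply \eqref{E:I2} with $(R^\mu,f)=(G^{\mu\nu},S_\nu)$. By \eqref{E:TY} and \eqref{E:CLOSED},
\[
\B\cD=-\p_\mu(S_\sigma G^{\mu\nu}\p_\nu J^\sigma)+J^\sigma Q_{\sigma\mu}(G^{\mu\nu},S_\nu)-Q(J^\sigma,S_\sigma).
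\]
The first term is $-S_\sigma\square J^\sigma-Q(J^\sigma,S_\sigma)$, which proves \eqref{E:TD}.

For $\cC$, apply \eqref{E:I2} to $(G^{\mu\nu},W_{\nu\lambda})$ and to $(J_s^\mu,S_\lambda)$, and subtract:
\[
\B\cC_\lambda=J^\sigma Q_{\sigma\mu}(G^{\mu\nu},W_{\nu\lambda})-J^\sigma Q_{\sigma\mu}(J_s^\mu,S_\lambda)+\mathrm I+\mathrm{II}+\mathrm{III},
\]
where
\[
\mathrm I=\p_\mu(G^{\mu\nu}\B W_{\nu\lambda}-J_s^\mu\B S_\lambda),\qquad
\mathrm{II}=-G^{\mu\nu}\p_\mu J^\sigma\p_\sigma W_{\nu\lambda},\qquad
\mathrm{III}=J_s^\mu\p_\mu J^\sigma\p_\sigma S_\lambda .
\]

\emph{The term} $\mathrm I$. By \eqref{E:TY},
\[
G^{\mu\nu}\B W_{\nu\lambda}-J_s^\mu\B S_\lambda=-W_{\sigma\lambda}G^{\mu\nu}\p_\nu J^\sigma+S_\lambda G^{\mu\nu}\p_\nu\Theta-\big(Z^\mu_\sigma\p_\lambda J^\sigma+S^\mu\p_\lambda\Theta\big).
\]
By \eqref{E:DJ}, the expression in parentheses equals $N^{\mu\kappa}\p_\lambda\beta_\kappa+Z^\mu_\sigma a^\sigma_\lambda+S^\mu b_\lambda$. The main cancellation comes from the antisymmetry of $N$. It gives $N^{\mu\kappa}\p_\mu\beta_\kappa=\frac12N^{\mu\kappa}W_{\mu\kappa}$, so that \eqref{E:I1} becomes
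\[
\p_\mu(N^{\mu\kappa}\p_\lambda\beta_\kappa)=\tfrac12\p_\lambda(N^{\mu\kappa}W_{\mu\kappa})+Q_{\mu\lambda}(N^{\mu\kappa},\beta_\kappa).
\]
Therefore
\begin{align*}
\mathrm I={}&-W_{\sigma\lambda}\square J^\sigma-Q(J^\sigma,W_{\sigma\lambda})+S_\lambda\square\Theta+Q(\Theta,S_\lambda)\\
&-Q_{\mu\lambda}(N^{\mu\kappa},\beta_\kappa)-\tfrac12\p_\lambda(N^{\mu\kappa}W_{\mu\kappa})-\p_\mu(Z^\mu_\sigma a^\sigma_\lambda+S^\mu b_\lambda).
\end{align*}

\emph{The term} $\mathrm{II}$. By \eqref{E:CLOSED} and \eqref{E:DJ},
\[
\mathrm{II}=-Q(J^\sigma,W_{\sigma\lambda})-G^{\mu\nu}(G^{\sigma\kappa}\p_\mu\beta_\kappa+a^\sigma_\mu)\p_\lambda W_{\nu\sigma}.
\]
Since $W_{\nu\sigma}$ is antisymmetric, only the antisymmetric part $\frac12W_{\mu\kappa}$ of $\p_\mu\beta_\kappa$ contributes. Hence
\[
\mathrm{II}=-Q(J^\sigma,W_{\sigma\lambda})-(\tfrac12W^{\nu\sigma}+G^{\mu\nu}a^\sigma_\mu)\p_\lambda W_{\nu\sigma}.
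\]

\emph{The term} $\mathrm{III}$. By \eqref{E:DJ} and $\p_\mu\beta_\kappa=\p_\kappa\beta_\mu+W_{\mu\kappa}$,
\[
\mathrm{III}=J_s^\mu Q(\beta_\mu,S_\lambda)+J_s^\mu(G^{\sigma\kappa}W_{\mu\kappa}+a^\sigma_\mu)\p_\sigma S_\lambda .
\]
Adding the three terms gives \eqref{E:TC}.

\subsection{Deriving the wave equations}
By \eqref{E:DJ} and $\p_\lambda\beta_\nu=\p_\nu\beta_\lambda-W_{\nu\lambda}$,
\[
0=\p_\mu\p_\lambda J^\mu=\square\beta_\lambda-\p_\mu\big(G^{\mu\nu}W_{\nu\lambda}-J_s^\mu S_\lambda-J_\gamma^\mu\p_\lambda\gamma\big),
\]
which is \eqref{E:WBETA}. Equation \eqref{E:WENT} is the product rule. By \eqref{E:CLOSED}, $\square S_\lambda=\p_\mu(G^{\mu\nu}\p_\lambda S_\nu)$, so \eqref{E:I1} gives \eqref{E:WS}.

Finally, \eqref{E:CLOSED} gives $\p_\nu W_{\alpha\lambda}=\p_\alpha W_{\nu\lambda}-\p_\lambda W_{\nu\alpha}$. By \eqref{E:I1} and the definition of $\cC$,
\[
\p_\mu(G^{\mu\nu}\p_\alpha W_{\nu\lambda})=\p_\alpha(\cC_\lambda+J_s^\mu\p_\lambda S_\mu)+Q_{\mu\alpha}(G^{\mu\nu},W_{\nu\lambda}).
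\]
Subtract the same identity with $\alpha$ and $\lambda$ exchanged. Since
\[
\p_\alpha(J_s^\mu\p_\lambda S_\mu)-\p_\lambda(J_s^\mu\p_\alpha S_\mu)=Q_{\alpha\lambda}(J_s^\mu,S_\mu),
\]
we obtain \eqref{E:WW}. \qed

\end{document}
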